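\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}

\title{\textbf{The Morse index and the number of ends for two free boundary problems in $\R^2$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We estimate the Morse index of entire solutions to two free boundary models of phase transition in $\R^2$. A solution with $2k$ ends and $h$ holes has index at least $2k-3+h$. For the free boundary Allen-Cahn problem the index is also at most $2k-3+2h$, both bounds are attained, and every nonnegative integer except $2$ is the index of a solution. For the Allen-Cahn equation our method improves the known lower bound $k-1$ to $2k-3$.
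\end{abstract}

\tableofcontents

\section{Introduction}

A complete minimal surface in $\R^3$ has finite Morse index exactly when it has finite total curvature (Fischer-Colbrie \cite{FC}). This qualitative statement has quantitative versions. The index can be studied through the Gauss map \cite{MR,EK}, and it controls the genus and the number of ends \cite{Ros,CM}.

For the Allen-Cahn equation
\begin{equation}\label{AC}
\Delta u=W'(u),\qquad |u|<1,
\end{equation}
Wang and Wei \cite{WW} proved that finite Morse index solutions in $\R^2$ have finitely many ends, and that solutions of index one have four. Mantoulidis \cite{Man} proved that a solution with $2k$ ends has index at least $k-1$. For the integrable sine-Gordon potential the index is $k(k-1)/2$, by Liu and Wei \cite{LW}. For recent work in higher dimensions see \cite{FS,LWWW,Hu}.

In \cite{Wang}, Wang proved the finiteness of ends for two free boundary versions of \eqref{AC} in $\R^2$, and left open the relation between the index and the number of ends. This relation is the subject of the present paper.

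Throughout, solutions are classical: $u$ is continuous, $\Omega$ is a smooth domain lying locally on one side of its boundary, and $u$ is smooth on $\overline\Omega$. Unless $u$ is one dimensional, $\Omega$ is connected \cite[Theorems 1.3 and 1.7]{Wang}. We write $n$ for the outer unit normal of $\Omega$, and $H=-\dv n$ for the curvature of $\partial\Omega$. A \emph{hole} is a bounded component of $\Omega^c$. The Morse index $\ind(u)$ is the supremum of the dimensions of the subspaces of $C_0^\infty(\R^2)$ on which the second variation $Q$ is negative definite.

\subsection{The first problem}

The first problem, known as the free boundary Allen-Cahn problem (see also \cite{CFFS}), is
\begin{equation}\label{P1}
\left\{\begin{aligned}
&\Delta u=0&&\mbox{in }\Omega:=\{-1<u<1\},\\
&u=\pm1&&\mbox{outside }\Omega,\\
&|\nabla u|=1&&\mbox{on }\partial\Omega.
\end{aligned}\right.
\end{equation}
Here $Q(\eta)=\int_\Omega|\nabla\eta|^2-\int_{\partial\Omega}H\eta^2$. Let $\nul(u)$ be the dimension of the space of bounded harmonic functions in $\Omega$ with $\partial_n\eta=H\eta$ on $\partial\Omega$. By \cite[Theorem 1.1]{Wang}, stability outside a compact set implies that $\Omega$ has finitely many ends. Our main result is the following.

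\begin{thm}\label{main1}
Let $u$ be a solution of \eqref{P1} in $\R^2$ which is not one dimensional. The following are equivalent:
\begin{enumerate}
\item[(a)] $u$ has finite Morse index;
\item[(b)] $u$ is stable outside a compact set;
\item[(c)] $\int_{\partial\Omega}H<+\infty$;
\item[(d)] $\Omega^c$ has finitely many components.
\end{enumerate}
In this case $\Omega$ has an even number $2k\ge4$ of ends and $\Omega^c$ has $2k$ unbounded components. If $h$ is the number of holes, then
\begin{equation}\label{bounds}
2k-3+h\ \le\ \ind(u)\ \le\ \ind(u)+\nul(u)-2\ \le\ 2k-3+2h.
\end{equation}
In particular, if $\Omega$ is simply connected, then $\ind(u)=2k-3$ and the only bounded Jacobi fields are those given by translations.
\end{thm}

It is natural to expect the exact formula $\ind(u)=2k-3+h$. The next theorem shows that this lower bound is optimal, but that the formula is false. In fact the topology of $\Omega$ does not determine the index.

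\begin{thm}\label{sharp}
There exist solutions of \eqref{P1} with the following data:
\begin{enumerate}
\item any $k\ge2$, $h=0$ and $\ind(u)=2k-3$;
\item any $k\ge3$, $h=1$ and $\ind(u)=2k-2$;
\item $k=4$, $h=1$ and $\ind(u)=7$.
\end{enumerate}
\end{thm}

So for eight ends and one hole, both values allowed by \eqref{bounds} occur.

\begin{coro}\label{low}
For solutions of \eqref{P1} in $\R^2$ the following hold.
\begin{enumerate}
\item A solution has index $1$ if and only if it has finite index and four ends. Up to rigid motions these solutions are given, for $\alpha\in(0,\pi/2)$ and $|\zeta|<1$, by
\begin{equation}\label{four}
x_1+ix_2=\int_0^\zeta f(w)\,dw,\qquad u=\operatorname{Re}\int_0^\zeta wf(w)\,dw+\frac{4\alpha}{\pi}-1,
\end{equation}
where $f(w)=\frac8\pi\sin2\alpha\,(w^4-2w^2\cos2\alpha+1)^{-1}$.
\item No solution has index $2$. A solution has index $3$ if and only if it has six ends and no hole.
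\item Every positive integer $I\ne2$ is the index of a solution. Among solutions of index $I$, the maximal number of components of $\Omega^c$ is $I+3$, and the maximal number of ends is $2\lfloor(I+3)/2\rfloor$.
\end{enumerate}
\end{coro}

Four end solutions of \eqref{P1} were studied before by Du, Gui and Wang \cite{DGW}. Under the correspondence of Traizet \cite{Tra}, the solutions in \eqref{four} and in Theorem \ref{sharp} (1), (2) are the counterparts of Scherk's surfaces and of Karcher's saddle towers \cite{Kar}. The absence of holes for four ends parallels a theorem of Meeks and Wolf \cite{MW}. We give direct proofs of these facts, but what is new about these solutions is their index. For the Bernoulli problem, results analogous to the equivalences in Theorem \ref{main1} are due to Basulto and Kamburov \cite{BK,BK2}.

\subsection{The second problem}

The second problem is
\begin{equation}\label{P2}
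\left\{\begin{aligned}
&\Delta u=W'(u)&&\mbox{in }\Omega:=\{u>0\},\\
&u=0&&\mbox{outside }\Omega,\\
&|\nabla u|=\sqrt{2W(0)}&&\mbox{on }\partial\Omega,
\end{aligned}\right.
\end{equation}
with
\[Q(\eta)=\int_\Omega\left(|\nabla\eta|^2+W''(u)\eta^2\right)-\int_{\partial\Omega}\Big(H-\frac{W'(0)}{\sqrt{2W(0)}}\Big)\eta^2.\]
We take $W$ smooth and otherwise as in \cite{Wang}. That is, $W\ge0$, $W(1)=0$, $W>0$ and $W'\le0$ on $[0,1)$, $W''$ has a positive lower bound on $[\gamma,+\infty)$ for some $\gamma<1$, and $W'(u)\ge c(u-1)^q$ for $u>1$ and some $q>1$. The ends of $u$ are the unbounded branches of $\partial\Omega$. Each unbounded component of $\Omega^c$ carries two of them.

\begin{thm}\label{main2}
Let $u$ be a finite Morse index solution of \eqref{P2} in $\R^2$ which is not one dimensional. If $u$ has $2k$ ends and $h$ holes, then
\[\ind(u)\ge 2k-3+h.\]
\end{thm}

The proof also applies when there is no free boundary. Let $W$ be smooth on $[-1,1]$ and positive in $(-1,1)$, with $W(\pm1)=W'(\pm1)=0$, $W''(\pm1)=2$, and with $0$ as its only critical point in $(-1,1)$. The standard example is $W=(1-u^2)^2/4$.

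\begin{thm}\label{main3}
A finite Morse index solution of \eqref{AC} in $\R^2$ with $2k$ ends satisfies $\ind(u)\ge2k-3$. In particular, a solution of index at most $2$ has at most four ends.
\end{thm}

This improves the bound of \cite{Man} for every $k\ge3$. By \cite{LW}, equality holds for the sine-Gordon potential when $k=2,3$. We do not claim that Theorems \ref{main2} and \ref{main3} are optimal for every $k$. For the first problem, we do not determine which values in \eqref{bounds} occur when $h\ge2$.

\subsection{Idea of the proof}

By the Modica inequality, the matrix
\[M=\Big(W(u)-\frac12|\nabla u|^2\Big)I+\nabla u\otimes\nabla u\]
is nonnegative. In dimension $2$ it is the Hessian of a convex function $U$. This function is known from the Hamiltonian identities of Gui \cite{Gui} and from the work of Smyrnelis \cite{Smy}. We evaluate the second inner variation (see Le \cite{Le}) on vector fields $X=M^{-1}\nabla\varphi$. The main observation is that its integrand is \emph{pointwise} nonpositive as soon as $\varphi$ solves a linear, uniformly elliptic equation. We then solve this equation with one prescribed constant on each region where $u$ is at or near a well. There are $2k+h$ such regions. Only the three dimensional space spanned by $1,U_{x_1},U_{x_2}$ gives no negative direction, and this is the lower bound.

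For the upper bound we use the conformal description of $\Omega$, as in \cite{HHP,Tra}. The index becomes the number of Steklov eigenvalues below $1$ on a branched cover of the disc, and we exhibit a large subspace on which the complexified form is positive.

Section \ref{sec2} contains what is common to all three equations, including the statement of a general lower bound. Part I treats the first problem. Part II treats the second problem and the Allen-Cahn equation. The general lower bound is proved in Part III, which depends only on Section \ref{sec2}.

\section{Uniform estimates}\label{sec2}

Put $W\equiv1/2$ in the first problem and $\Omega=\R^2$ for \eqref{AC}. From now on $u$ is not one dimensional. In all three cases $\Delta u=W'(u)$ in $\Omega$, while on $\partial\Omega$ the function $u$ is locally constant and $|\nabla u|^2=2W(u)$. We abbreviate $W=W(u)$, $u_i=\partial_iu$, and
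\[p:=\nabla u,\qquad e:=W+\tfrac12|p|^2,\qquad \xi:=W-\tfrac12|p|^2.\]
We use two known facts. The first is that $u<1$ in the second problem \cite[Proposition 6.1]{Wang}. The second is the Modica inequality $\xi\ge0$, see \cite{Mod} and \cite[Propositions 2.1 and 6.3]{Wang}. As the wells are nondegenerate, we have on $\overline\Omega$
\begin{equation}\label{basic}
0<W\le e\le2W\le C,\qquad |W'|\le C\sqrt W,\qquad |\nabla\log W(u)|\le C.
\end{equation}
On $\partial\Omega$ the equation reads $u_{nn}=W'+Hu_n$. Hence in all cases
\begin{equation}\label{Q}
Q(\eta)=\int_\Omega\left(|\nabla\eta|^2+W''\eta^2\right)-\int_{\partial\Omega}\frac{u_{nn}}{u_n}\eta^2 .
\end{equation}

\begin{lem}\label{strict}
In $\Omega$, $\xi>0$. On $\partial\Omega$, $\partial_n\xi=-2WH<0$.
\end{lem}
\begin{proof}
Where $p\ne0$, let $\nu=p/|p|$. Then $\partial_\nu\xi=|p|(W'-u_{\nu\nu})$ and
\[\Delta\xi=W'^2-|\nabla^2u|^2\le\frac{W'+u_{\nu\nu}}{|p|}\,\partial_\nu\xi .\]
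Since $p\ne0$ at the zeros of $\xi$, the strong maximum principle gives $\xi>0$ or $\xi\equiv0$. In the latter case a primitive of $du/\sqrt{2W(u)}$ is harmonic with gradient of unit length. It is then affine, and $u$ is one dimensional. So $\xi>0$. Finally $\partial_n\xi=u_n(W'-u_{nn})=-2WH$, which is negative by the Hopf lemma.
\end{proof}

Let $M:=\xi I+p\otimes p$. Its eigenvalues are $e$ and $\xi$, and
\[Mp=ep,\qquad \tr M=2W,\qquad\det M=e\xi.\]

\begin{lem}\label{convex}
There is a convex function $U\in C^{1,1}(\R^2)$ with $\nabla^2U=M\chi_\Omega$. The map $Y:=\nabla U$ is constant on each component of $\Omega^c$. These components are convex, and $Y$ takes different values on different components.
\end{lem}
\begin{proof}
Let $c_l:=u_1u_{2l}-u_2u_{1l}$. From $\Delta u=W'$ we get
\begin{equation}\label{cl}
\xi_1=c_2,\qquad\xi_2=-c_1.
\end{equation}
This says that the rows of $M$ are curl free in $\Omega$. On $\partial\Omega$, $M$ annihilates the tangent vector, so the rows of $M\chi_\Omega$ are curl free in $\R^2$. As this matrix is symmetric, bounded and nonnegative, $U$ exists. Clearly $Y$ is constant on each component of $\Omega^c$. If $Y(x)=Y(x')$ with $x\ne x'$, then $U$ is affine on $[x,x']$. Since $M>0$ in $\Omega$, this segment lies in $\Omega^c$. The remaining claims follow.
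\end{proof}

Let $\mathcal P:=Y(\Omega^c)$. We call a point $y\in\overline{Y(\Omega)}$ a \emph{corner} if there are a unit vector $v$ and $c>0$ such that
\begin{equation}\label{corner}
(y-Y(x))\cdot v\ge c|y-Y(x)|,\qquad\forall x\in\R^2.
\end{equation}

\begin{thm}\label{general}
Assume that $\Omega^c$ has finitely many components. Let $\mathcal K$ be a finite, possibly empty, set of corners such that
\begin{equation}\label{hyp}
\min\{1,\dist(Y(x),\mathcal K)\}\le C\sqrt{W(u(x))},\qquad\forall x\in\Omega.
\end{equation}
Then $\ind(u)\ge\#(\mathcal P\cup\mathcal K)-3$.
\end{thm}

If $\mathcal K=\emptyset$, the left side of \eqref{hyp} is understood to be $1$. The proof is postponed to Part III.

\part{The first problem}

In this part $z=x_1+ix_2$ and $g:=u_1-iu_2$. The function $g$ is holomorphic, with $|g|<1$ in $\Omega$ and $|g|=1$ on $\partial\Omega$. Let $\theta:=\arg g$. By Lemma \ref{strict}, $\partial_n|g|=H$, so $H\,ds=d\theta$ along the positively oriented boundary. We also put $\omega:=2\partial u=g\,dz$.

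\section{Finiteness of ends}\label{sec3}

The implication (a)$\Rightarrow$(b) in Theorem \ref{main1} is standard: otherwise there are infinitely many negative directions with disjoint supports.

\begin{lem}\label{bcd}
In Theorem \ref{main1}, (b)$\Rightarrow$(c)$\Rightarrow$(d).
\end{lem}
\begin{proof}
Let $u$ be stable outside $B_{R_0}$. Test $Q$ with a function which vanishes near $\overline{B_{R_0}}$, equals $1$ on $B_R\setminus B_{2R_0}$, and is a logarithmic cut-off on $B_{R^2}\setminus B_R$. Its Dirichlet energy is bounded as $R\to+\infty$. This gives (c).

Since $H>0$, no component $D$ of $\Omega^c$ contains a line. So $\partial D$ is a single curve. Its total curvature is $2\pi$ if $D$ is bounded, and $\pi-\alpha_D$ otherwise, where $\alpha_D$ is the opening of the recession cone of $D$. These cones have disjoint interiors, so $\sum\alpha_D\le2\pi$. Hence the number of components is at most $2+\frac1\pi\int_{\partial\Omega}H$.
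\end{proof}

\begin{prop}\label{model}
Assume (d), and let $h$ be the number of holes. Then $\Omega^c$ has $2k\ge4$ unbounded components. Moreover $\overline\Omega$ is conformal to $\overline\Sigma\setminus\{q_1,\dots,q_{2k}\}$, where $\Sigma$ is a smooth bounded planar domain with outer boundary $\Gamma_0$ and inner boundaries $\Gamma_1,\dots,\Gamma_h$, and $q_j\in\Gamma_0$. On the arcs of $\Gamma_0$ between the $q_j$, $u$ is alternately $1$ and $-1$. The form $\omega$ has simple poles at the $q_j$. The function $g$ is smooth on $\overline\Sigma$ and has
\[d:=k-1+h\]
zeros, counted with multiplicity.
\end{prop}
\begin{proof}
Let $m$ be the number of unbounded components of $\Omega^c$. Suppose $m=0$. Then $u$ is bounded and harmonic near infinity, so $g=O(|z|^{-2})$. Along $\partial\Omega$ we have $\operatorname{Re}(g\,dz)=0$, that is, $g^2dz=-d\bar z$. Cauchy's theorem gives $\int_{\partial\Omega}z\,d\bar z=-\int_{\partial\Omega}zg^2dz=0$. Thus $\Omega^c$ has zero area, so it is empty and $u$ is constant. This is excluded, hence $m\ge1$.

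The union of $\Omega$ and the holes is simply connected, and its boundary in the Riemann sphere is locally connected. So its Riemann map extends continuously to the closed unit disc. The $m$ boundary curves correspond to $m$ open arcs. The rest of the circle is mapped to $\infty$, so it contains no arc and consists of $m$ points $q_j$. Removing the preimages of the holes we obtain $\Sigma$.

Extend $g$ by reflection to a meromorphic function in a punctured neighborhood of $q_j$. It has modulus one only on $\Gamma_0$, and along each arc $\theta$ increases strictly, by at most $\pi$. So each value of modulus one is taken at most twice. By Picard's theorem $q_j$ is not an essential singularity. Hence $g$ is holomorphic at $q_j$, with $|g(q_j)|=1$.

Take a coordinate $\zeta$ centered at $q_j$ in which $\Sigma$ is the upper half plane. By reflection, $u-c\arg\zeta$ extends harmonically across $0$, where $\pi c$ is the jump of the boundary values. If $c=0$, then $dz=\omega/g$ is regular at $q_j$, although $z\to\infty$ there. So the boundary values alternate, $m=2k$, and $\omega$ has simple poles.

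Now $\omega$ extends to the double of $\Sigma$, which has genus $h$. It has $2k$ poles, hence $2h-2+2k$ zeros. They are symmetric and none lies on $\partial\Sigma$. So $\omega$, and therefore $g$, has $k-1+h$ zeros in $\Sigma$. Finally $g$ winds at least once along each $\Gamma_j$, so $d\ge h+1$ and $k\ge2$.
\end{proof}

The ends of $\Omega$ correspond to the points $q_j$, so there are $2k$ of them.

\section{Estimates on the index}\label{sec4}

By conformal invariance,
\[Q(\eta)=\int_\Sigma|\nabla\eta|^2-\int_{\partial\Sigma}\eta^2d\theta .\]
Points have zero capacity, so functions vanishing near the $q_j$ are dense in $H^1(\Sigma)$. Hence $\ind(u)$ is the number of eigenvalues $\sigma<1$ of the Steklov problem
\[\Delta\eta=0\ \mbox{ in }\Sigma,\qquad\partial_n\eta\,ds=\sigma\eta\,d\theta\ \mbox{ on }\partial\Sigma.\]
This number is finite, which proves (d)$\Rightarrow$(a). By the Caccioppoli inequality with logarithmic cut-offs, bounded Jacobi fields belong to $H^1(\Sigma)$. So $\nul(u)$ is the multiplicity of the eigenvalue $1$. It is at least $2$, because $\operatorname{Re}g$ and $\operatorname{Im}g$ are eigenfunctions.

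Extend $Q$ to a Hermitian form on the space $\mathcal H$ of complex harmonic functions which are smooth on $\overline\Sigma$. Let $\mathcal O\subset\mathcal H$ be the holomorphic ones, and put
\[\Pi_0:=\Big\{gf_1+\overline{gf_2}:\ f_1,f_2\in\mathcal O,\ \int_{\Gamma_0}f_1\,d\theta=\int_{\Gamma_0}f_2\,d\theta=0\Big\}.\]
For $c\in\C^h$, let $F_c\in\mathcal H$ be equal to $0$ on $\Gamma_0$ and to $c_jg$ on $\Gamma_j$.

\begin{prop}\label{upper}
The space $\Pi:=\Pi_0+\{F_c:c\in\C^h\}$ has codimension $2d+1$ in $\mathcal H$, the sum is direct, and $Q$ is positive definite on $\Pi$.
\end{prop}
\begin{proof}
Write $\partial=\partial_\zeta$ and $\bar\partial=\partial_{\bar\zeta}$, where $\zeta$ is the coordinate of $\Sigma$, and let $\|\cdot\|$ be the norm of $L^2(\Sigma)$. By Stokes' theorem,
\[\frac1i\int_{\partial\Sigma}\overline{F'}\,dF=2\int_\Sigma\left(\partial F\,\overline{\partial F'}-\bar\partial F\,\overline{\bar\partial F'}\right).\]
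Since $dg=ig\,d\theta$ along $\partial\Sigma$, it follows that
\begin{equation}\label{herm}
Q(F,F')=4\int_\Sigma\bar\partial F\,\overline{\bar\partial F'}+\frac1i\int_{\partial\Sigma}\overline{(F'/g)}\;d(F/g).
\end{equation}
Let $G=F_c+gf_1$. On the boundary, $G/g-f_1$ is locally constant. So \eqref{herm} gives
\[Q(G)=4\|\bar\partial F_c\|^2+2\|\partial f_1\|^2,\qquad Q(\overline{gf_2})=Q(gf_2)=2\|\partial f_2\|^2,\]
and
\[Q(G,\overline{gf_2})=Q(gf_2,\overline G)=\frac1i\int_{\partial\Sigma}gG\,df_2=2\int_\Sigma g\,\bar\partial F_c\,\partial f_2 .\]
Using $|g|\le1$ and $4ab\le3a^2+\frac43b^2$, we obtain
\[Q\big(F_c+gf_1+\overline{gf_2}\big)\ge\|\bar\partial F_c\|^2+2\|\partial f_1\|^2+\tfrac23\|\partial f_2\|^2.\]
If the right side vanishes, then $f_1=f_2=0$ by the normalization. Also $F_c$ is then holomorphic and zero on $\Gamma_0$, so $c=0$. Hence $Q$ is positive definite on $\Pi$ and the sum is direct.

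The space $\mathcal O+\overline{\mathcal O}$ has codimension $h$ in $\mathcal H$, the obstruction being the periods of $\partial F\,d\zeta$. The functions $gf$ with $\int_{\Gamma_0}f\,d\theta=0$ form a subspace of codimension $d+1$ in $\mathcal O$, which contains no nonzero constant. Since $\mathcal O\cap\overline{\mathcal O}=\C$, the codimension of $\Pi_0$ in $\mathcal H$ is $h+2(d+1)-1$. Thus that of $\Pi$ is $2d+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Only \eqref{bounds} remains. Since $W\equiv1/2$, Theorem \ref{general} applies with $\mathcal K=\emptyset$. By Lemma \ref{convex}, $\#\mathcal P=2k+h$, which gives the first inequality. The second is $\nul(u)\ge2$. The eigenfunctions with $\sigma\le1$ span a subspace of $\mathcal H$ on which $Q\le0$, so it meets $\Pi$ trivially. Therefore $\ind(u)+\nul(u)\le2d+1=2k-1+2h$.
\end{proof}

\section{Examples}\label{sec5}

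We first reverse Proposition \ref{model}. Let $\Sigma$, $\Gamma_j$ and $q_j$ be as there. Let $u$ be a bounded harmonic function in $\Sigma$ with alternating values $\pm1$ on the $2k$ arcs of $\Gamma_0$, and with a constant value $1$ or $-1$ on each of $\Gamma_1,\dots,\Gamma_h$. By the Hopf lemma and the count on the double, $\omega=2\partial u$ has $k-1+h$ zeros, all in $\Sigma$. For $I\subset\partial\Sigma$, let $\theta(I)$ be $2\pi$ times the sum of the harmonic measures of $I$ at these zeros.

Assume that $\theta(\Gamma_j)=2\pi$ for $j\ge1$. Then the sum of the Green functions with poles at the zeros of $\omega$ is $-\log|g|$ for a single valued holomorphic function $g$. The argument of $g$ increases by $\theta(I)$ along a boundary arc $I$.

\begin{lem}\label{real}
Assume moreover that $\omega/g$ is exact, and that $\theta(I)\le\pi$ for each of the $2k$ arcs. Then $z=\int\omega/g$ is an embedding of $\overline\Sigma\setminus\{q_j\}$, and $u\circ z^{-1}$ extends to a solution of \eqref{P1} with $2k$ ends and $h$ holes.
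\end{lem}
\begin{proof}
The map $z$ is an immersion up to the boundary. It is proper, because it has logarithmic singularities at the $q_j$. In the coordinate $z$ we have $u_1-iu_2=g$. So $|\nabla u|=1$ on the boundary, and $H\,ds=d\theta>0$. The image of each $\Gamma_j$, $j\ge1$, is a closed locally convex curve of total curvature $2\pi$. The image of each arc is a complete locally convex curve of total curvature at most $\pi$. Such curves are embedded and bound closed convex sets, which lie locally on the side opposite to $\Sigma$. Glue these sets to $\overline\Sigma\setminus\{q_j\}$. We get a connected surface without boundary and a proper local homeomorphism from it to $\R^2$. This is a covering, hence a homeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp} (1)]
Take the unit disc with $2k$ equal arcs. By symmetry $g=\zeta^{k-1}$, so $\theta(I)=\pi(k-1)/k$ on each arc. Apply Lemma \ref{real} and Theorem \ref{main1}.
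\end{proof}

In the other two examples $\Sigma$ is a quotient of the strip $\{w=s+it:0<t<1\}$ by a translation, with $\Gamma_0=\{t=0\}$, and $u=-1$ on $\Gamma_1=\{t=1\}$. The harmonic measure of $\Gamma_1$ at $w$ is the height $t$.

\begin{proof}[Proof of Theorem \ref{sharp} (2)]
{\bf Step 1.} Fix $\theta_0$ with $\max\{2\pi/k,\pi-2\pi/k\}<\theta_0<\pi$. For $L>0$ let $\Sigma$ be the strip modulo $kL$. Let $g$ have modulus one on $\partial\Sigma$ and simple zeros at the $k$ points $i/k+L\Z$. It exists because their heights add up to $1$. Along $\Gamma_0$ its argument increases by $2\pi(1-1/k)$ in each period $L$. So there is a unique $\ell=\ell(L)\in(0,L/2)$, continuous in $L$, such that it increases by $\theta_0$ on $[-\ell,\ell]$. On $[\ell,L-\ell]$ it increases by less than $\pi$.

Let $u=-1$ on $[-\ell,\ell]+L\Z$ and $u=1$ on the rest of $\Gamma_0$. By symmetry $u_s(i/k)=0$. We look for $L$ such that $u_t(i/k)=0$.

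As $L\to0$, the measure $d\theta$ becomes equidistributed on $\Gamma_0$, so $2\ell/L$ has a limit less than $1$. Then $u\to-1+c(1-t)$ in the open strip, with $c>0$. Hence $u_t(i/k)<0$ for small $L$.

As $L\to+\infty$, $\ell$ tends to a finite limit $\ell_\infty$ and $u\to1-2t-2v$. Here $v$ is the harmonic measure of $[-\ell_\infty,\ell_\infty]$ in the strip, and $v(i/k)=\theta_0/2\pi$. Integrating the Poisson kernel gives, on $\{s=0\}$,
\[\tan\frac{\pi v}2=\tanh\frac{\pi\ell_\infty}2\,\cot\frac{\pi t}2,\qquad\mbox{hence}\qquad v_t=-\frac{\sin\pi v}{\sin\pi t}.\]
So $u_t(i/k)\to2\sin(\theta_0/2)/\sin(\pi/k)-2>0$.

Thus for some $L$ the form $\omega$ vanishes at the $k$ zeros of $g$, and it has no other zeros. The translation $T(w)=w+L$ preserves $\omega$, and $g\circ T=\lambda g$ with $\lambda=e^{-2\pi i/k}$. It multiplies the period of $\omega/g$ by $\lambda^{-1}$, so this period vanishes. Lemma \ref{real} gives a solution with $2k$ ends, $h=1$ and $d=k$.

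{\bf Step 2.} By Proposition \ref{upper} and conjugation, $Q$ is positive definite on both $\Pi=\Pi_0\oplus\C F_1$ and $\overline\Pi=\Pi_0\oplus\C\overline{F_1}$. Composition with $T$ preserves $Q$ and $\Pi_0$. It multiplies $F_1$ by $\lambda$ and $\overline{F_1}$ by $\bar\lambda$, and $\bar\lambda\neq\lambda$ because $k\ge3$. Hence $\Pi+\overline\Pi$ has codimension $2d$, and each eigenspace of $T$ in it lies in $\Pi$ or in $\overline\Pi$. These eigenspaces are orthogonal for $Q$, so $Q$ is positive definite on $\Pi+\overline\Pi$. This gives $\ind(u)\le2d-2=2k-2$. The opposite inequality is in \eqref{bounds}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp} (3)]
We glue two copies of a solution with six ends.

{\bf Step 1.} For small $\delta>0$ consider the Blaschke product $b=\zeta(\zeta^2+\delta)/(1+\delta\zeta^2)$. Its critical points in the disc are the zeros of $g=(\zeta^2+\varepsilon)/(1+\varepsilon\zeta^2)$, where $\varepsilon=\delta/3+O(\delta^3)$. At $\zeta=e^{i\tau}$ we have, up to $O(\delta^2)$,
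\[\beta:=\arg b=3\tau-2\delta\sin2\tau,\qquad\theta=2\tau-\frac{2\delta}3\sin2\tau=\frac{2\beta}3+\frac{2\delta}3\sin\frac{2\beta}3 .\]
For $\gamma\in(0,\pi)$, let $u_\gamma$ have boundary values $-1$ on the arcs $I_j=\{|\beta-2\pi j|<\gamma\}$, $j=0,\pm1$, and $1$ elsewhere. It is the composition of $b$ with a harmonic function without critical points. So its critical points are the zeros of $g$. Up to $O(\delta^2)$,
\[\theta(I_0)=\frac{4\gamma}3+\frac{4\delta}3\sin\frac{2\gamma}3,\qquad\theta(I_{\pm1})=\frac{4\gamma}3-\frac{2\delta}3\sin\frac{2\gamma}3 .\]
The quantity $\theta(I_0)$ is strictly increasing in $\gamma$, and equals $\pi$ at some $\gamma_0=3\pi/4+O(\delta)$. There $\theta(I_{\pm1})=\pi-2\delta+O(\delta^2)$, and the other three arcs have $\theta=\pi/3+O(\delta)$. Fix $\delta$ so small that these values are less than $\pi$ and $\pi/2$ respectively. By Lemma \ref{real} and Theorem \ref{main1}, $u_{\gamma_0}$ gives a solution of index $3$.

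{\bf Step 2.} Map the disc onto the strip so that $I_0$ becomes $\{t=1\}$ and conjugation becomes $s\mapsto-s$. The arcs $I_{\pm1}$ become two bounded intervals $\pm J_\gamma$. The heights of the two critical points of $u_\gamma$ add up to $\theta(I_0)/2\pi$.

For large $L$ let $\Sigma$ be the strip modulo $2L$. Let $u=-1$ on $\pm J_\gamma+L\Z$ and $u=1$ on the rest of $\Gamma_0$. Then $k=4$, $h=1$, and $\omega$ has four zeros. As $L\to+\infty$, $u\to u_\gamma$ locally uniformly in the strip, uniformly for $\gamma$ near $\gamma_0$. By Hurwitz's theorem, the zeros of $\omega$ are two points converging to the critical points of $u_\gamma$, together with their translates by $L$. So $\theta(\Gamma_1)$, which is continuous in $\gamma$, tends to $2\theta(I_0)$. We can therefore choose $\gamma=\gamma(L)\to\gamma_0$ such that $\theta(\Gamma_1)=2\pi$.

Now $\theta(\Gamma_0)=6\pi$, so the corresponding function $g$ satisfies $g(w+L)=-g(w)$. Hence $\omega/g$ is exact. On the three arcs of bounded length in each period, $\theta$ converges to the values in Step 1. On the remaining arc it converges to the sum of two values less than $\pi/2$. So Lemma \ref{real} applies for large $L$.

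{\bf Step 3.} The reflection $s\mapsto L-s$ is a symmetry of $u$ and of $|g|$. It fixes the segments $\{s=\pm L/2\}$, which divide $\Sigma$ into two halves $\Sigma^\pm$. After multiplying $g$ by a constant of modulus one, the Jacobi field $\operatorname{Im}g$ vanishes on both segments. Let $\eta^\pm:=\chi_{\Sigma^\pm}\operatorname{Im}g\in H^1(\Sigma)$. Then $Q(\eta^\pm,\eta)=0$ for every $\eta\in H^1(\Sigma)$ vanishing outside $\Sigma^\pm$.

The second variation of $u_{\gamma_0}$ is negative definite on a three dimensional space of functions with compact support in the closed strip. The density of $d\theta$ converges locally uniformly as $L\to+\infty$. So for large $L$, $Q$ is negative definite on three dimensional spaces $E^\pm$ supported in the two halves. On the eight dimensional space
\[E:=E^+\oplus E^-\oplus\operatorname{span}\{\eta^+,\eta^-\}\]
we have $Q\le0$, with equality only on $\operatorname{span}\{\eta^+,\eta^-\}$.

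Suppose $\ind(u)\le6$. Then $E$ contains a plane orthogonal in $L^2(d\theta)$ to all eigenfunctions with $\sigma<1$. On this orthogonal complement $Q\ge0$, with equality only for Jacobi fields. So the plane is $\operatorname{span}\{\eta^+,\eta^-\}$ and $\eta^+$ is harmonic, which is absurd. Thus $\ind(u)\ge7$, and equality holds by \eqref{bounds}.
\end{proof}

\section{Solutions with four ends}\label{sec6}

Assume (d). In complex notation $Mv=\frac12(v+\bar g^2\bar v)$, that is,
\[dY=\tfrac12\big(\omega/g+\overline{g\omega}\big).\]
So $Y$ is harmonic in $\Sigma$. Since $du=\operatorname{Re}\omega$, the function $Y-\overline{g(q_j)}\,u$ is smooth near $q_j$. Hence $Y$ is bounded, and its boundary value jumps at $q_j$ by $\overline{g(q_j)}$ times the jump of $u$. Numbering the $q_j$ cyclically and summing the jumps, we get
\begin{equation}\label{bal}
\sum_j(-1)^jg(q_j)=0.
\end{equation}

\begin{lem}\label{nohole}
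If $k=2$, then $h=0$.
\end{lem}
\begin{proof}
Suppose there is a hole $D$. Replacing $u$ by $-u$ if necessary, assume $u=-1$ on $D$. The values of $Y$ on the four arcs are distinct, and consecutive ones are at distance $2$. So they form a rhombus. Let $\ell$ be the signed distance to the diagonal joining the two vertices at which $u=-1$, with the sign chosen so that $\ell(Y)\ge0$ on $D$. At the other two vertices $\ell=\pm a$, where $0<a<2$.

The bounded harmonic function $f:=u+1-\frac2a\ell(Y)$ is nonnegative on the four arcs and nonpositive on $\partial D$. By the maximum principle, it attains its minimum on the boundary of some hole. It is constant on this closed curve, so $\partial_nf\le0$ everywhere on it. But $Mn=n$ on $\partial\Omega$, and therefore $\partial_nf=u_n-\frac2a\nabla\ell\cdot n$. At a point where $n=-\nabla\ell$, this is at least $\frac2a-1>0$, a contradiction.
\end{proof}

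\begin{proof}[Proof of Corollary \ref{low}]
One dimensional solutions are stable. By Lemma \ref{nohole} and \eqref{bounds}, $\ind(u)=1$ if $k=2$. If $k\ge3$, then $\ind(u)\ge3$, with equality exactly when $k=3$ and $h=0$. Together with Theorem \ref{sharp}, this proves everything except \eqref{four}.

If $k=2$, then $d=1$, so we can take $\Sigma$ to be the unit disc and $g=\zeta$. By \eqref{bal} the chords $[q_1,q_3]$ and $[q_2,q_4]$ have the same midpoint, so they are diameters. After a rotation the $q_j$ are $\pm e^{\pm i\alpha}$, and $u=1$ on the arcs containing $\pm1$. The Poisson formula gives $u(0)=4\alpha/\pi-1$ and $\omega=\zeta f(\zeta)\,d\zeta$, which is \eqref{four}. Conversely, Lemma \ref{real} applies for every $\alpha\in(0,\pi/2)$.
\end{proof}

\part{The second problem}

\section{Refined asymptotics at infinity}\label{sec7}

In this part $u$ is a finite Morse index solution of \eqref{P2} or of \eqref{AC}. Let $\Gamma:=\partial\Omega$ in the first case and $\Gamma:=\{u=0\}$ in the second. We quote the following structure results.
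\begin{itemize}
\item For \eqref{P2} (\cite[Theorem 1.4, Corollary 1.5, Remark 10.2]{Wang}): $\Omega^c$ has finitely many components, and $k\ge2$ of them are unbounded. Each of the $2k$ ends is asymptotic to a half line. Ends belonging to different components have different directions.
\item For \eqref{AC} (\cite{WW}): outside a compact set, $\Gamma$ consists of $2k$ curves asymptotic to half lines with pairwise different directions.
\item In both cases $\int_{\Omega\cap B_R}W(u)\le CR$ for $R\ge1$.
\end{itemize}

Let $Z$ be the union of the rays from the origin in the directions of the ends, and let $\rho(x):=\dist(x,Z)$. The Hausdorff distance between $\Gamma$ and $Z$ is finite, say less than $R_0$. We call a component $\mathcal C$ of $\R^2\setminus Z$ a \emph{phase sector} if $\mathcal C\cap\{\rho>R_0\}\subset\Omega$. For \eqref{AC} all $2k$ sectors are phase sectors. For \eqref{P2}, the recession cones of the unbounded components of $\Omega^c$ meet only at the origin, and the phase sectors are the $k$ sectors between them. In both cases every point of $\Omega\cap\{\rho>R_0\}$ lies in a phase sector.

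Note also that $Y$ is bounded. Indeed, $\int_{B_R}\Delta U\le CR$ shows that the circular means of $U$ grow at most linearly. As $U$ is convex, it is Lipschitz.

Fix a phase sector $\mathcal C$. We assume that $u>0$ in $\mathcal C\cap\{\rho>R_0\}$, the other sign being symmetric. Let $\kappa:=\sqrt{W''(1)}$.

\begin{lem}\label{decay}
After enlarging $R_0$, we have $W(u)\ge c>0$ in $\Omega\cap\{\rho\le R_0\}$, and
\[ce^{-\frac54\kappa\rho}\le\sqrt{W(u)}\le Ce^{-\frac34\kappa\rho}\qquad\mbox{in }\mathcal C\cap\{\rho>R_0\}.\]
\end{lem}
\begin{proof}
Let $x_j\in\mathcal C$ with $\rho(x_j)\to+\infty$. A subsequence of $u(x_j+\cdot)$ converges to a bounded superharmonic function in $\R^2$, hence to a constant $a\in[0,1]$. For every $r>0$,
\[2\pi r^2W(a)=\lim_j\int_{B_r(x_j)}\dv Y\le2\pi r\sup|Y|.\]
So $a=1$. Thus $u\to1$ as $\rho\to+\infty$ in $\mathcal C$. After enlarging $R_0$, in $\mathcal C\cap\{\rho>R_0\}$ we have
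\[\Delta(1-u)\ge\big(\tfrac45\kappa\big)^2(1-u),\qquad\big|\nabla\log\sqrt{W(u)}\big|\le\frac{|W'|}{\sqrt{2W}}\le\tfrac54\kappa,\]
the second by the Modica inequality. Comparison with radial solutions in discs gives the upper bound.

On $\Gamma$, $W(u)=W(0)>0$. By \eqref{basic}, $W(u)\ge c$ at all points of $\Omega$ within a fixed distance of $\Gamma$, in particular where $\rho\le R_0$. Integrating the gradient bound along the shortest segment to $Z$ gives the lower bound.
\end{proof}

\begin{lem}\label{corners}
There is a corner $y_{\mathcal C}\notin Y(\R^2)$ such that
\[|Y-y_{\mathcal C}|\le C\sqrt{W(u)}\qquad\mbox{in }\mathcal C\cap\{\rho>R_0\}.\]
Different phase sectors give different corners.
\end{lem}
\begin{proof}
By Lemma \ref{decay}, $|\nabla Y|\le Ce^{-\frac32\kappa\rho}$ in $\mathcal C\cap\{\rho>R_0\}$. So $Y$ has a limit $y_{\mathcal C}$ at infinity, the same in all closed subsectors of $\mathcal C$. Let $\alpha\in(0,2\pi)$ be the opening of $\mathcal C$ and let $v$ be its unit bisector. Then $\rho(x+tv)\ge\rho(x)+t\sin(\alpha/2)$ for $x\in\mathcal C$ and $t\ge0$. Integrating in $t$, we get for $\rho(x)>R_0$
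\[|Y(x)-y_{\mathcal C}|\le Ce^{-\frac32\kappa\rho(x)}\le C\sqrt{W(u(x))}.\]

For any $x\in\R^2$ and $v'\in\mathcal C$, the function $t\mapsto Y(x+tv')\cdot v'$ is nondecreasing, and it is strictly increasing for large $t$. Hence
\begin{equation}\label{mono}
(y_{\mathcal C}-Y(x))\cdot v'>0 .
\end{equation}
So $y_{\mathcal C}$ is not a value of $Y$. Since $v'$ ranges over a neighborhood of $v$, \eqref{corner} holds.

Suppose $y_{\mathcal C}=y_{\mathcal C'}=:y$ for two different phase sectors. Then \eqref{mono} holds for all $v'$ in the open convex cone generated by $\mathcal C\cup\mathcal C'$. This cone does not contain the origin, so it contains a boundary ray of $\mathcal C$, with unit direction $v_0$. As $v_0$ is interior to the cone, $|y-Y|\le C(y-Y)\cdot v_0$ in $\R^2$. By convexity of $U$,
\[(Y(x+tv_0)-Y(x'))\cdot(x+tv_0-x')\ge0,\qquad\forall x,x'\in\R^2.\]
Divide by $t$, let $t\to+\infty$, and then let $Y(x')\to y$. We find that $Y(x+tv_0)\cdot v_0\to y\cdot v_0$, and hence $Y(x+tv_0)\to y$, for every $x$. Therefore the translates by $tv_0$ of $\dv Y=2W(u)\chi_\Omega$ tend to $0$ as distributions. However, $\mathcal C\cap\{R_0<\rho<R_0+1\}$ contains a half strip parallel to $v_0$, and $W(u)\ge c$ there by Lemma \ref{decay}. This is a contradiction.
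\end{proof}

\begin{proof}[Proof of Theorems \ref{main2} and \ref{main3}]
Let $\mathcal K$ be the set of the corners $y_{\mathcal C}$. It is disjoint from $\mathcal P$, and \eqref{hyp} holds by Lemmas \ref{decay} and \ref{corners}. For \eqref{P2}, $\#\mathcal P=k+h$ and $\#\mathcal K=k$. For \eqref{AC}, $\mathcal P=\emptyset$ and $\#\mathcal K=2k$. Apply Theorem \ref{general}.
\end{proof}

\part{Proof of Theorem \ref{general}}

\section{The second inner variation}\label{sec8}

For a vector field $X=(X^1,X^2)$ we write $(\nabla X)_{il}=X^i_l=\partial_lX^i$. For a $2\times2$ matrix $A$, let
\[q(A):=\frac{|A^Tp|^2}{e^2}+\frac{2\det A}{e}.\]
By \eqref{basic}, $|q(A)|\le C|A|^2/W$. If $S$ is symmetric and trace free, then $|Sp|^2=\frac12|S|^2|p|^2$ and $\det S=-\frac12|S|^2$. So
\begin{equation}\label{neg}
q(S)=-\frac{W}{e^2}|S|^2\le-\frac{|S|^2}{4W}.
\end{equation}

\begin{lem}\label{inner}
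If $X$ is smooth on $\overline\Omega$ with bounded support, then
\[Q(X\cdot\nabla u)=\int_\Omega\left(|(\nabla X)^Tp|^2+2\xi\det\nabla X\right)=\int_\Omega q(M\nabla X).\]
\end{lem}
\begin{proof}
Let $\eta=X^iu_i$. Using $\nabla\Delta u=W''\nabla u$, we compute
\[|\nabla\eta|^2+W''\eta^2-\dv(\eta\nabla^2u\,X)=|(\nabla X)^Tp|^2+X^iX^j_l(u_ju_{il}-u_iu_{jl}).\]
Put $\vartheta_l:=X^1X^2_l-X^2X^1_l$. By \eqref{cl}, the last term is $-c_l\vartheta_l=\xi_2\vartheta_1-\xi_1\vartheta_2$. Since $\xi=0$ on $\partial\Omega$, its integral equals
\[\int_\Omega\xi(\partial_1\vartheta_2-\partial_2\vartheta_1)=\int_\Omega2\xi\det\nabla X.\]
On $\partial\Omega$, $|\nabla u|$ is locally constant, so $\nabla^2u\,n=u_{nn}n$. Hence the boundary term $\eta\nabla^2u(X,n)$ equals $(u_{nn}/u_n)\eta^2$. In view of \eqref{Q}, this proves the first equality. The second follows from $Mp=ep$ and $\det M=e\xi$.
\end{proof}

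We now introduce the operator
\[\mathcal L\varphi:=\Delta\varphi-\frac{2W'(u)}{e}\,\nabla u\cdot\nabla\varphi .\]
Its drift is smooth on $\overline\Omega$, and it is bounded by \eqref{basic}.

\begin{lem}\label{key}
Let $\varphi$ be smooth on $\overline\Omega$ and locally constant on $\partial\Omega$. Then $X:=M^{-1}\nabla\varphi$ is smooth on $\overline\Omega$, and $S:=M\nabla X$ is symmetric with trace $\mathcal L\varphi$. If $\mathcal L\varphi=0$, then for every $\chi\in C_0^\infty(\R^2)$,
\begin{equation}\label{cut}
Q(\chi X\cdot\nabla u)\le-\frac18\int_\Omega\chi^2\frac{|S|^2}W+C\int_\Omega|\nabla\chi|^2\frac{|\nabla\varphi|^2}W .
\end{equation}
\end{lem}
\begin{proof}
Near $\partial\Omega$, let $\nu=p/|p|$ and $\tau=\nu^\perp$. Then
\[X=\frac{\nabla\varphi\cdot\nu}e\,\nu+\frac{\nabla\varphi\cdot\tau}\xi\,\tau .\]
Both $\nabla\varphi\cdot\tau$ and $\xi$ vanish on $\partial\Omega$, and $\partial_n\xi\ne0$ there. So $X$ is smooth up to the boundary.

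Differentiating $U_{ij}X^j=\varphi_i$ gives $S_{il}=\varphi_{il}-U_{ilj}X^j$, which is symmetric. Since $\Delta U=2W(u)$ and $p\cdot X=p\cdot\nabla\varphi/e$,
\[\tr S=\Delta\varphi-2W'\,p\cdot X=\mathcal L\varphi.\]
Finally $M\nabla(\chi X)=\chi S+\nabla\varphi\otimes\nabla\chi$. So \eqref{cut} follows from Lemma \ref{inner}, \eqref{neg} and the Cauchy inequality.
\end{proof}

Taking $X$ constant in this computation, we see that $\mathcal LY^1=\mathcal LY^2=0$.

\section{Construction of negative directions}\label{sec9}

Let $V:=\mathcal P\cup\mathcal K$.

\begin{lem}\label{exist}
For each $a:V\to\R$ there is a solution $\varphi\in C^\infty(\overline\Omega)$ of $\mathcal L\varphi=0$ such that
\begin{enumerate}
\item $\varphi=a(Y)$ on $\partial\Omega$;
\item $|\varphi-a(y)|\le C|Y-y|$ in $\Omega$, for every $y\in\mathcal K$;
\item $\int_{\Omega\cap B_R}|\nabla\varphi|^2/W\le CR^2$ for all $R\ge1$.
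\end{enumerate}
\end{lem}
\begin{proof}
Take $\Psi\in C_0^\infty(\R^2)$ with $\Psi=a$ on $V$, and let $\psi:=\Psi\circ Y$. Then $\psi$ is bounded and $|\nabla\psi|\le C|M|\le CW$. For $R$ such that $\partial B_R$ is transversal to $\partial\Omega$, solve $\mathcal L\varphi_R=0$ in $\Omega\cap B_R$ with boundary values $\psi$. By the maximum principle, $|\varphi_R|\le\sup|\Psi|$.

Let $y\in\mathcal K$ and let $v$ be as in \eqref{corner}. Then
\[|\psi-a(y)|\le C|Y-y|\le C(y-Y)\cdot v .\]
The last function is annihilated by $\mathcal L$. So the maximum principle gives $|\varphi_R-a(y)|\le C(y-Y)\cdot v$, with $C$ independent of $R$. By Schauder estimates, a subsequence of $\varphi_R$ converges smoothly on compact subsets of $\overline\Omega$. The limit $\varphi$ satisfies (1) and (2). Moreover, by \eqref{hyp},
\[|\varphi-\psi|\le C\min\{1,\dist(Y,\mathcal K)\}\le C\sqrt W.\]

Let $\chi$ be a standard cut-off function for $B_R\subset B_{2R}$. Multiply $\mathcal L\varphi=0$ by $\chi^2(\varphi-\psi)/W$, which vanishes on $\partial\Omega$, and integrate by parts. The drift, $\nabla\log W(u)$, $\nabla\chi$, $\nabla\psi/\sqrt W$ and $(\varphi-\psi)/\sqrt W$ are all bounded. Hence
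\[\int_\Omega\chi^2\frac{|\nabla\varphi|^2}W\le C\int_\Omega\chi\frac{|\nabla\varphi|}{\sqrt W}.\]
The Cauchy inequality gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Apply Lemma \ref{exist} to a basis of $\R^V$ and extend linearly. We get $\varphi_a$, and then $X_a$ and $S_a$ as in Lemma \ref{key}, all depending linearly on $a$.

Suppose $S_a\equiv0$. Since $M$ is invertible in the connected set $\Omega$, $X_a$ is constant. Then $\varphi_a=X_a\cdot Y+\mbox{const}$. By (1) and (2) of Lemma \ref{exist}, and because $\mathcal K\subset\overline{Y(\Omega)}$, $a$ is the restriction to $V$ of an affine function. Such restrictions form a space of dimension at most $3$. Let $E\subset\R^V$ be a complement of it. Since $E$ is finite dimensional, there are $r,c>0$ such that
\[\int_{\Omega\cap B_r}\frac{|S_a|^2}W\ge c|a|^2,\qquad\forall a\in E.\]

For $R>\max\{r,2\}$ take $\chi\in C_0^\infty(B_{R^2})$ with $\chi=1$ in $B_R$ and $|\nabla\chi|\le C/(|x|\log R)$. Summing Lemma \ref{exist} (3) over dyadic annuli and using \eqref{cut}, we obtain
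\[Q(\chi X_a\cdot\nabla u)\le\Big(-\frac c8+\frac C{\log R}\Big)|a|^2,\qquad\forall a\in E.\]
The functions $\chi X_a\cdot\nabla u$ are smooth on $\overline\Omega$ with bounded support, so they extend to elements of $C_0^\infty(\R^2)$. For large $R$ they form a space of dimension $\dim E\ge\#V-3$ on which $Q$ is negative definite.
\end{proof}

\end{document}
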